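\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Branched covers and volume bounds for families of Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one-parameter families of Lagrangian tori in $\R^{4}$ are subject to constraints of the order of the volume, although they have measure zero. If a Hamiltonian diffeomorphism moves the solid torus $S^{1}(1)\times D^{2}(a)$ into a ball of integer capacity $R$, then $a\leq 12R^{2}$. By contrast, each torus in this family can be moved into a ball of any capacity greater than $3$. For a rational family which collapses onto a circle with multiplicity at least two, the maximal number of disjoint Hamiltonian images in a ball grows like the volume of the ball. The proof uses the signature of cyclic covers branched along pseudoholomorphic curves of high genus.
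\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The packing number of a compact subset $Y$ of a symplectic manifold is the supremum of all $n$ for which there are Hamiltonian diffeomorphisms $\phi_{1},\dots,\phi_{n}$ with
$$
\phi_{i}(Y)\cap\phi_{j}(Y)=\emptyset,\quad i\neq j.
$$
It is equal to one exactly when $Y$ is nondisplaceable. Extending work of Fukaya-Oh-Ohta-Ono \cite{FOOO}, Sun \cite{Su} found a one-parameter family of nondisplaceable Lagrangian tori near every chain of Lagrangian spheres in a closed symplectic 4-manifold. These tori lie over a segment of rational slope in a moment polygon.

We ask how much rigidity such a family keeps when it is displaceable and no Floer cohomology is available. The basic case is that of a large ball in $\R^{4}$. The question belongs to the packing problem for integral Lagrangian tori posed by Hind-Kerman \cite{HK1}, and to the Lagrangian Poincar\'e recurrence problem of Ginzburg and Viterbo \cite{GG}. We show that in two situations the family behaves as though it occupied a definite volume.

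\subsection{Main results}
Let $\mu=(\mu_{1},\mu_{2})=(\pi\abs{z_{1}}^{2},\pi\abs{z_{2}}^{2})$ be the moment map of $\C^{2}$ and let
$$
B(R)=\lbrace \mu_{1}+\mu_{2}<R\rbrace
$$
be the ball of capacity $R$. Its volume is $R^{2}/2$. Throughout the paper $R$ is a positive integer; for other balls one rounds the capacity up.

Let $I\subset\R^{2}_{\geq 0}$ be a compact segment which is not contained in a coordinate axis. We call $I$ \emph{integral} if it lies on a line
$$
qx_{1}-sx_{2}=h,\qquad s,q,h\in\Z,\quad \gcd(s,q)=1.
$$
Its affine length is the number $a>0$ such that its endpoints differ by $a\cdot(s,q)$. The hypersurface $Y_{I}=\mu^{-1}(I)$ is swept out by the Lagrangian product tori over $I$. Every segment of rational slope becomes integral after a rescaling.

\begin{theorem}\label{thm:length}
Let $I$ be an integral segment of affine length $a$. If a Hamiltonian diffeomorphism of $\C^{2}$ maps $Y_{I}$ into $B(R)$, then
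$$
a\leq 12R^{2}=24\operatorname{vol}B(R).
$$
\end{theorem}

The main example is $I=\lbrace 1\rbrace\times[0,a]$. Then $Y_{I}=S^{1}(1)\times D^{2}(a)$ is a face of the polydisk $P(1,a)=\lbrace\mu_{1}\leq 1,\ \mu_{2}\leq a\rbrace$. Hind-Opshtein \cite{HO} proved that each torus $\mu^{-1}(1,x)$ can be moved into a ball of any capacity greater than $3$, however large $x$ is. On the other hand, symplectic folding moves the whole polydisk into a ball of capacity $O(\sqrt{a})$ as $a\rightarrow\infty$, see \cite{Sc}. Hence Theorem \ref{thm:length} has the optimal order. Up to a universal constant, one face of a long polydisk is as hard to embed as the polydisk itself.

This gives an obstruction to embedding open sets which cannot be expressed in terms of their volume and their cylindrical capacity.

\begin{corollary}\label{cor:domain}
For every $R$ and every $\epsilon>0$ there is a bounded contractible open subset of the cylinder $\lbrace\mu_{1}<1+\epsilon\rbrace$ which has volume less than $\epsilon$ and admits no symplectic embedding into $B(R)$.
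\end{corollary}

Next we consider many copies of a family which may be very short. Write $\operatorname{Pack}(Y,R)$ for the supremum of the number of pairwise disjoint images of $Y$ under Hamiltonian diffeomorphisms of $\C^{2}$, all contained in $B(R)$.

\begin{theorem}\label{thm:packing}
Let $I=\lbrace(b+s\tau,q\tau)\mid 0\leq\tau\leq a\rbrace\subset\R^{2}_{\geq0}$, where $b$ is a positive integer, $a>0$, $\gcd(s,q)=1$ and $q\geq 2$. Then
$$
\operatorname{Pack}(Y_{I},R)\leq\Big(70R\Big(1+\frac{1}{a}\Big)+q\Big)^{2}.
$$
In particular, for fixed $I$ and large $R$, the ratio $\operatorname{Pack}(Y_{I},R)/\operatorname{vol}B(R)$ lies between two positive constants.
\end{theorem}

For example, let $b=1$ and $(s,q)=(-1,2)$. For small $a$ the set $Y_{I}$ is an arbitrarily thin neighborhood of the shortest closed characteristic in the ellipsoid $\lbrace 2\mu_{1}+\mu_{2}=2\rbrace$.

\begin{corollary}\label{cor:recurrence}
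Let $I$ be as in Theorem \ref{thm:packing} and let $\phi$ be a compactly supported Hamiltonian diffeomorphism of $\C^{2}$. Then the integers $k>0$ with $\phi^{k}(Y_{I})\cap Y_{I}\neq\emptyset$ form a set of positive lower density.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item We prove both theorems in a stronger form, for embeddings into $\C P^{2}$ which satisfy only an integrality condition. See Theorems \ref{thm:one} and \ref{thm:many}.
\item Some condition on actions is necessary. A thin neighborhood of $S^{1}(1)\times D^{2}(a)$ embeds non-exactly into a thin polydisk, and hence into a small ball. Similarly, the horizontal translates of the segment in Theorem \ref{thm:packing} give a continuum of disjoint families.
\item We do not decide whether a single Lagrangian torus has finite packing number in every four-dimensional ball. We also do not prove Theorem \ref{thm:packing} for $q=1$. Remark \ref{rem:q1} explains where the argument stops.
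\end{enumerate}
\end{remark}

The idea of the proof is as follows. We take a pseudoholomorphic curve of degree $d$ in $\C P^{2}$ through about $d^{2}/2$ points of the hypersurface. After a degeneration of the almost complex structure, the curve contains a long annulus through almost every one of these points. Under a condition on linking numbers, parallel annuli produce an isotropic subspace in the homology of a cyclic cover branched along the curve. Integrality forces this subspace to be larger than the signature of the cover allows.

The paper is organized as follows. Section 2 collects the known results that we use. In Section 3 we describe the degeneration and treat a single long family, which gives Theorem \ref{thm:length} and Corollary \ref{cor:domain}. In Section 4 we treat many short families, which gives Theorem \ref{thm:packing} and Corollary \ref{cor:recurrence}. The appendix contains the topological lemma used in both proofs.

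\section{Preliminaries}
Let $X=\C P^{2}$ carry the Fubini-Study form $\omega$ for which a line has area $R$. We identify $B(R)$ with the complement of a line. For $d\geq 1$ set
$$
g(d)=\frac{(d-1)(d-2)}{2},\qquad m(d)=\frac{d(d+3)}{2}=g(d)+3d-1.
$$
An embedded connected pseudoholomorphic curve of degree $d$ has genus $g(d)$ and area $dR$.

We use the following existence theorem of Gromov and Taubes, see \cite{Gr}, \cite{Ta}, \cite{Mc}. For every compatible almost complex structure $J$ on $X$ and any $m(d)$ points, there is a $J$-holomorphic curve of degree $d$ through these points, possibly reducible and with multiplicities. We need a standard refinement.

\begin{lemma}\label{lem:curves}
Let $K\subset X$ be a compact set with a neighborhood on which $\omega$ is exact, and let $J_{0}$ be a compatible almost complex structure on this neighborhood. Suppose that finitely many degrees $d_{j}$ are given, together with sets $P_{j}\subset X$ of $m(d_{j})$ points. Then there is a compatible $J$ on $X$, equal to $J_{0}$ on $K$, such that each $P_{j}$ lies on an embedded connected $J$-holomorphic curve of degree $d_{j}$.
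\end{lemma}
\begin{proof}
No nonconstant closed $J$-curve lies in $K$. So every simple curve has an injective point outside $K$. For a generic extension $J$, all moduli spaces of simple curves through a subset of one of the $P_{j}$ are therefore regular, see \cite[Section 2.1]{We}.

The space of simple curves of degree $e$ and genus $\gamma$ through $l$ given points has dimension $2(3e-1+\gamma-l)$. By the adjunction inequality $\gamma\leq g(e)$, with equality only for embedded curves. Hence a simple curve of degree $e$ contains at most $m(e)$ points of $P_{j}$, and it is embedded if it contains that many. The function $m$ is strictly increasing and satisfies $m(e)+m(e')<m(e+e')$. So the curve of degree $d_{j}$ through $P_{j}$ has one component, of multiplicity one, and this component is embedded.
\end{proof}

Next we recall two theorems of Bishop \cite{Bi}, see also \cite[Sections 15, 16 and 18]{Ch}. By an analytic curve we mean a closed analytic subset of pure dimension one.

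\begin{theorem}\label{thm:bishop}
Let $M$ be a K\"ahler manifold.
\begin{enumerate}
\item Consider analytic curves of uniformly bounded area in an increasing sequence of open sets which exhaust $M$. A subsequence converges as currents to an analytic curve in $M$ with positive integer multiplicities. The supports converge locally in the Hausdorff sense.
\item Let $E\subset M$ be a closed analytic subset. The closure of an analytic curve of finite area in $M\setminus E$ is an analytic curve in $M$.
\end{enumerate}
\end{theorem}

Finally, let $C\subset X$ be a smoothly embedded closed connected oriented surface of degree $d>0$ and genus $g$. Let $\ell$ be a prime dividing $d$. The linking number
$$
\lk_{C}\colon H_{1}(X\setminus C;\Z)\rightarrow\Z/\ell
$$
sends a cycle to the intersection number of $C$ with a chain bounding that cycle. It defines a cyclic cover $Z\rightarrow X$ of degree $\ell$, branched along $C$. Put
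$$
r=\lfloor \ell/2\rfloor,\qquad \chi=\exp(2\pi i r\lk_{C}/\ell),\qquad \kappa_{\ell}=\frac{r(\ell-r)}{\ell^{2}}.
$$
Then $\kappa_{2}=1/4$, and $\kappa_{\ell}\geq 2/9$ for every prime $\ell$. The twisted homology $H_{2}(X\setminus C;\C_{\chi})$, with its Hermitian intersection form, is the corresponding eigenspace of the deck transformation in $H_{2}(Z;\C)$.

\begin{theorem}[Rokhlin \cite{Ro}, see also \cite{CG}]\label{thm:rokhlin}
The intersection form on $H_{2}(X\setminus C;\C_{\chi})$ is nondegenerate. It has rank $1+2g$ and signature $1-2\kappa_{\ell}d^{2}$.
\end{theorem}

In particular an isotropic subspace has dimension at most $1+g-\kappa_{\ell}d^{2}$.

\section{Example: a face of the polydisk}
In this section we set up the degeneration for any finite collection of families. We then apply it to a single one.

\subsection{Integral tubes}
Let $s$ and $q\geq1$ be coprime integers and let $a,\delta>0$. Set
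$$
D=\lbrace z\in\C\mid\pi\abs{z}^{2}<qa\rbrace,\qquad \widetilde{N}=(\R/\Z)\times(-\delta,\delta)\times D,
$$
with coordinates $(\theta,p,z)$. The group $\Z_{q}$ acts freely on $\widetilde{N}$, with generator
$$
(\theta,p,z)\mapsto(\theta+1/q,\ p,\ e^{2\pi is/q}z).
$$
This action preserves the one-form
$$
\alpha=p\,d\theta+\tfrac{1}{2}\operatorname{Im}(\bar{z}\,dz).
$$

\begin{definition}
A \emph{tube} of order $q$ and length $a$ is a symplectically embedded copy $N\subset X$ of $(\widetilde{N}/\Z_{q},d\alpha)$, for some $s$ and $\delta$. Its \emph{core} is the circle $\lbrace p=0,z=0\rbrace/\Z_{q}$. The tube is \emph{integral} if the core bounds a chain of integer area in $X$.
\end{definition}

The core generates $H_{1}(N;\Z)$, the form $\alpha$ vanishes on it, and $[\omega]$ is an integral class. So if the boundary of an integral 2-chain $S$ lies in a disjoint union of integral tubes, Stokes' theorem gives
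\begin{equation}\label{eq:integral}
\int_{S}\omega-\int_{\partial S}\alpha\in\Z.
\end{equation}

\begin{lemma}\label{lem:model}
Let $I$ be an integral segment of affine length $a$ and let $0<a'<a$. Let $\phi$ be a Hamiltonian diffeomorphism of $\C^{2}$ with $\phi(Y_{I})\subset B(R)$. Then every neighborhood of $\phi(Y_{I})$ contains an integral tube of order $1$ and length $a'$. If $I$ is as in Theorem \ref{thm:packing}, then every such neighborhood also contains an integral tube of order $q$ and length $a'$.
\end{lemma}
\begin{proof}
The function $p=q\mu_{1}-s\mu_{2}-h$ generates a circle action. Make an integral change of action-angle coordinates over the open quadrant, so that $p$ is one of the actions and $\theta$ is its conjugate angle. The part of $Y_{I}$ over the interior of $I$ is then the product of the $\theta$-circle with an annulus of area $a$. Choose a relatively compact disk of area $a'$ in this annulus and take $\delta$ small. This gives a copy of $\widetilde{N}$ of order $1$ whose core has action $h$.

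In the situation of Theorem \ref{thm:packing} we have $h=qb$. Consider the map
$$
(\theta,p,z)\mapsto\big(e^{2\pi iq\theta}\sqrt{x_{1}/\pi},\ e^{-2\pi is\theta}z\big),\qquad x_{1}=b+\frac{p+s\pi\abs{z}^{2}}{q}.
$$
It is defined for $\pi\abs{z}^{2}<qa'$ and small $\abs{p}$, and it descends to an embedding of $\widetilde{N}/\Z_{q}$. It sends $\lbrace p=0\rbrace$ into $Y_{I}$ and pulls the radial Liouville form back to $\alpha+qb\,d\theta$. So it is symplectic and the core has action $b$.

Since $\phi$ preserves the actions of loops, the images under $\phi$ of these models are integral tubes when $\delta$ is small.
\end{proof}

We give $\widetilde{N}$ the complex coordinates $(w,z)$, where
$$
w=\sqrt{\frac{\delta+p}{\delta-p}}\;e^{2\pi i\theta},\qquad p=\delta\,\frac{\abs{w}^{2}-1}{\abs{w}^{2}+1}.
$$
Then $\widetilde{N}=\C^{*}\times D$, and $dp\wedge d\theta$ is the Fubini-Study form of area $2\delta$ in the variable $w$. Thus $d\alpha$ extends to a product K\"ahler form on $\C P^{1}\times D$. The group $\Z_{q}$ acts holomorphically, so $N$ inherits a compatible integrable complex structure $J_{0}$. The annuli $\lbrace z=\mathrm{const}\rbrace$ have infinite modulus, and $J_{0}$ does not extend to $X$.

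\subsection{Degeneration of the complex structure}\label{sec:degeneration}
Fix finitely many disjoint integral tubes of length $a$, a degree $d$, and $m(d)$ points in the union of the tubes. Let $K_{\nu}$ be an increasing sequence of compact subsets of this union whose interiors exhaust it. By Lemma \ref{lem:curves} there are compatible structures $J_{\nu}$, equal to $J_{0}$ on $K_{\nu}$, and embedded connected $J_{\nu}$-curves $C_{\nu}$ of degree $d$ through the given points.

For a tube $N$, let $\widetilde{C}_{\nu}\subset\C^{*}\times D$ be the preimage of $C_{\nu}\cap N$. Its area is at most $qdR$. By Theorem \ref{thm:bishop}(1) we may pass to a subsequence such that, in every tube, $\widetilde{C}_{\nu}$ converges to an analytic curve of finite area. Let $\Gamma$ be the support of the limit.

\begin{definition}
The tube $N$ is \emph{thin} if $\Gamma=\C^{*}\times\Sigma$ for a finite set $\Sigma\subset D$. Otherwise it is \emph{wide}.
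\end{definition}

For a thin tube, $\Sigma$ is $\Z_{q}$-invariant. It contains the $z$-coordinates of the lifts of all prescribed points in $N$.

\begin{proposition}\label{prop:wide}
The number of wide tubes is at most $dR/a$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:bishop}(2) the closure of $\Gamma$ in $\C P^{1}\times D$ is analytic. Suppose that all its irreducible components are fibers $\C P^{1}\times\lbrace z\rbrace$. Each fiber has area $2\delta$, so there are finitely many of them and the tube is thin.

Hence in a wide tube the projection to $D$ is nonconstant on some component. This projection is proper and holomorphic, so it is onto. The component therefore has area at least $qa$. By lower semicontinuity of area,
$$
\liminf_{\nu\rightarrow\infty}\int_{C_{\nu}\cap N}\omega\geq a.
$$
The tubes are disjoint and the symplectic surface $C_{\nu}$ has total area $dR$. The bound follows.
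\end{proof}

\subsection{Counting necks}\label{sec:necks}
Let $N$ be a thin tube. Fix a closed disk $D'\subset D$, centered at $0$, which contains $\Sigma$ in its interior. Let $A=\lbrace 1/2<\abs{w}<2\rbrace$. There are positive numbers $\epsilon_{\nu}\rightarrow0$ such that
\begin{equation}\label{eq:close}
\operatorname{dist}(z,\Sigma)<\epsilon_{\nu}\quad\text{on }\widetilde{C}_{\nu}\cap(A\times D').
\end{equation}

From now on $\nu$ is large. Then $\widetilde{C}_{\nu}\cap(A\times D')$ is a complex curve which stays away from $A\times\partial D'$. So $w$ presents it as a finite branched cover of $A$. The area bound shows that the degree of this cover is bounded independently of $\nu$. For each $\sigma\in\Sigma$ the part near $A\times\lbrace\sigma\rbrace$ is nonempty, so it covers all of $A$.

By the coarea formula and the area bound we can choose
$$
\rho_{\nu}\in[1,1+\sqrt{\epsilon_{\nu}}]
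$$
such that the slice $\abs{w}=\rho_{\nu}$ of this curve has length $O(\epsilon_{\nu}^{-1/2})$. The admissible values have positive measure. So we may also require that there is no branch point on the slice. Then $C_{\nu}$ is transverse to the solid torus
$$
\big(\lbrace\abs{w}=\rho_{\nu}\rbrace\times D'\big)/\Z_{q}\subset N
$$
and is disjoint from its boundary. The intersection is a union of circles, which we call \emph{necks}. The number of necks in $N$ is at least $\abs{\Sigma/\Z_{q}}$, and it is bounded independently of $\nu$.

\begin{proposition}\label{prop:necks}
Let $t$ be the number of components obtained by cutting $C_{\nu}$ along all necks in all thin tubes. For large $\nu$ we have $t\leq dR$, and the total number of necks is at most $g(d)+dR-1$.
\end{proposition}
\begin{proof}
If there are no necks the claim is clear, so assume that there are some.

First we show that the integral of $\alpha$ over each neck tends to zero. It is enough to consider a component $\gamma$ of the preimage of a neck in $\widetilde{N}$. On $\gamma$ the function $p$ is a constant which tends to zero, and $\int_{\gamma}d\theta$ is bounded. The loop $\gamma$ stays near one point $\sigma\in\Sigma$, so by \eqref{eq:close}
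$$
\Big\lvert\int_{\gamma}\bar{z}\,dz\Big\rvert=\Big\lvert\int_{\gamma}(\bar{z}-\bar{\sigma})\,dz\Big\rvert\leq\epsilon_{\nu}\cdot O(\epsilon_{\nu}^{-1/2}).
$$
This proves the claim. The number of necks is bounded, so by \eqref{eq:integral} the area of every component differs from an integer by $o(1)$.

Next we show that this integer is positive. Every component is adjacent to a neck in some tube. Hence it contains the image of a component of
$$
\widetilde{C}_{\nu}\cap\big(\lbrace \rho_{\nu}<\abs{w}<2\rbrace\times D'\big)\quad\text{or}\quad\widetilde{C}_{\nu}\cap\big(\lbrace 1/2<\abs{w}<\rho_{\nu}\rbrace\times D'\big).
$$
Such a piece covers an annulus in the $w$-plane whose area tends to $3\delta/5$. Its image in $N$ has area at least $\delta/(2q)$, which does not depend on $\nu$. Therefore every component has area at least $1-o(1)$. The areas add up to the integer $dR$, so $t\leq dR$ for large $\nu$.

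Finally, if $k$ disjoint circles cut a closed connected oriented surface of genus $g$ into $t$ pieces, then $k-t+1\leq g$. This gives the second assertion.
\end{proof}

\begin{remark}\label{rem:two}
The construction applies equally to two sequences of curves of different degrees, which by Lemma \ref{lem:curves} can be taken holomorphic for the same $J_{\nu}$. In a tube which is thin for both, we can use the same $D'$, $\epsilon_{\nu}$ and $\rho_{\nu}$. The two curves meet in finitely many points, so we may choose $\rho_{\nu}$ such that none of these points lies on a neck.
\end{remark}

\subsection{A single tube}
We now combine Proposition \ref{prop:necks} with Lemma \ref{lem:top} of the appendix.

\begin{theorem}\label{thm:one}
An integral tube of order $1$ in $X$ has length at most $12R^{2}$.
\end{theorem}
\begin{proof}
Suppose that the length satisfies $a>12R^{2}$. Put $d_{1}=4R$ and $d_{2}=12R$. Choose $m(d_{1})+m(d_{2})$ points in the tube with pairwise different $z$-coordinates. Let $C^{1}_{\nu}$ and $C^{2}_{\nu}$ be curves of degrees $d_{1}$ and $d_{2}$ as in Remark \ref{rem:two}. The first passes through $m(d_{1})$ of the points and the second through the others.

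Since $d_{j}R<a$, Proposition \ref{prop:wide} shows that the tube is thin for both sequences. The corresponding finite sets satisfy
$$
\abs{\Sigma_{j}}\geq m(d_{j}),\qquad\abs{\Sigma_{1}\cup\Sigma_{2}}\geq m(d_{1})+m(d_{2}).
$$
Fix a large $\nu$ and write $C^{j}=C^{j}_{\nu}$. Let $V=\lbrace\abs{w}=\rho_{\nu}\rbrace\times D'$, and let $c=\lbrace\abs{w}=\rho_{\nu}\rbrace\times\lbrace z_{0}\rbrace$ for some $z_{0}\in\partial D'$. By Proposition \ref{prop:necks}, $C^{j}\setminus V$ has at most $d_{j}R$ components. Both degrees are even, so $\lk_{C^{j}}(c)\in\Z/2$ is defined.

Suppose that $\lk_{C^{j}}(c)=0$. We apply Lemma \ref{lem:top} with $\ell=2$, using the disks of radius $\epsilon_{\nu}$ around the points of $\Sigma_{j}$. It gives
$$
m(d_{j})-1\leq g(d_{j})+d_{j}R-\tfrac{1}{4}d_{j}^{2},
$$
that is, $3d_{j}-2\leq d_{j}(R-d_{j}/4)$. This is false because $d_{j}\geq4R$. Hence both linking numbers are odd.

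We now use the union of the two curves. By positivity of intersections \cite[Appendix E]{MS}, a small isotopy of $C^{1}$ near $C^{1}\cap C^{2}$ makes them meet transversally in $d_{1}d_{2}$ positive points. Resolve these points in small balls disjoint from $V$. The result is an embedded connected oriented surface $C$ whose degree and genus are
$$
d=16R,\qquad g=g(d_{1})+g(d_{2})+d_{1}d_{2}-1.
$$
The resolution does not increase the number of pieces, so $C\setminus V$ has at most $d_{1}R+d_{2}R=dR$ components. Moreover
$$
\lk_{C}(c)=\lk_{C^{1}}(c)+\lk_{C^{2}}(c)=0.
$$
Lemma \ref{lem:top}, applied with the disks around $\Sigma_{1}\cup\Sigma_{2}$, gives
$$
m(d_{1})+m(d_{2})-1\leq g+dR-\tfrac{1}{4}d^{2}.
$$
This simplifies to
$$
3d-2\leq d_{1}d_{2}+dR-\tfrac{1}{4}d^{2}=48R^{2}+16R^{2}-64R^{2}=0,
$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Lemma \ref{lem:model} and Theorem \ref{thm:one} give $a'\leq12R^{2}$ for every $a'<a$.
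\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domain}]
Fix $a>12R^{2}$. For small $\eta>0$ let
$$
U_{\eta}=\lbrace\mu_{1}<1+\eta,\ \mu_{2}<\eta\rbrace\cup\lbrace\abs{\mu_{1}-1}<\eta,\ \mu_{2}<a\rbrace.
$$
Shrinking $z_{2}$ gives a deformation retraction of $U_{\eta}$ onto a disk, so $U_{\eta}$ is contractible. Its volume is at most $\eta(1+\eta)+2\eta a$. For small $\eta$ this is less than $\epsilon$, and $U_{\eta}$ lies in the required cylinder.

The second set in the union is the model of a tube of order $1$ and length $a$. Its core bounds a disk of area $1$ inside $U_{\eta}$. A symplectic embedding of $U_{\eta}$ into $B(R)$ would therefore produce an integral tube, contrary to Theorem \ref{thm:one}.
\end{proof}

\subsection{Relation with earlier work}
Polterovich-Shelukhin \cite{PS} obtained finite packing numbers and recurrence for certain displaceable tori in nonmonotone $S^{2}\times S^{2}$. They use the nondisplaceable links of Mak-Smith \cite{MkS}. Hind-Kerman \cite{HK1, HK2} proved intersection and packing results in $S^{2}\times S^{2}$ and in polydisks. In these results the size of the ambient space is tied to that of the torus. In Theorems \ref{thm:length} and \ref{thm:packing} the ball may be arbitrarily large.

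In the other direction, Bro\'ci\'c-Shelukhin \cite{BS} showed that Lagrangian Poincar\'e recurrence fails in dimensions at least six. Schmitz \cite{Sz} and Brendel-Kim \cite{BK} found tori with infinite packing number in some closed 4-manifolds.

Curves through many point constraints underlie Hutchings' elementary capacities \cite{Hu}. The argument of Proposition \ref{prop:necks}, which cuts a curve into pieces and compares their areas, follows an idea of Cieliebak-Mohnke \cite{CM} that is also used in \cite{HO} and \cite{HK1}. The use of the signature of a branched cover to restrict the position of a plane curve goes back to Arnold \cite{Ar} and Rokhlin \cite{Ro}. For pseudoholomorphic and symplectic curves it was developed in \cite{Or} and \cite{GK}, among other places. What we add is the combination of these tools: integrality makes the cycles in the branched cover almost independent.

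\section{Lagrangian tori near an exceptional circle}
With many tubes, the linking condition of Lemma \ref{lem:top} has to hold in most of them at once. For tubes of order $q\geq2$, we show that it can fail only if the curve has an extra neck along the core. Proposition \ref{prop:necks} leaves room for very few extra necks.

\subsection{Local computation in a tube}
We keep the notation of Sections \ref{sec:degeneration} and \ref{sec:necks}. Let $\ell$ be a prime which divides both the degree $d$ and the order $q$. Call a tube \emph{good} if it is thin and $0\notin\Sigma$.

\begin{lemma}\label{lem:local}
Let $N$ be a good tube with $\Sigma\neq\emptyset$. For large $\nu$ there is a solid torus $V\subset N$ which satisfies conditions \textup{(1)} and \textup{(2)} of Lemma \ref{lem:top} for $C_{\nu}$, with $k=\abs{\Sigma/\Z_{q}}$. The set $C_{\nu}\cap V$ is the union of the necks in $N$.
\end{lemma}
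\begin{proof}
The quotient $(\operatorname{int}D'\setminus\lbrace0\rbrace)/\Z_{q}$ is a connected surface. Choose a closed disk in it whose interior contains the finite set $\Sigma/\Z_{q}$. Lift this disk to a disk $\Delta\subset D'$. Then
$$
V=\lbrace\abs{w}=\rho_{\nu}\rbrace\times\Delta
$$
embeds in $N$. For large $\nu$ it contains all the necks of $N$. Condition (1) holds for the disks of radius $\epsilon_{\nu}$ around the points of $\Sigma\cap\Delta$.

Let $z_{0}\in\partial\Delta$. Since $0\notin\Sigma$, there is a path from $z_{0}$ to $0$ in $D'\setminus\Sigma$. By \eqref{eq:close}, for large $\nu$ the circles $\lbrace\abs{w}=\rho_{\nu}\rbrace\times\lbrace z\rbrace$ along this path miss $\widetilde{C}_{\nu}$. At $z=0$ the circle maps to $N$ as a $q$-fold cover of a loop. Hence the class of the circle over $z_{0}$ is divisible by $q$ in $H_{1}(X\setminus C_{\nu};\Z)$. Its linking number modulo $\ell$ is zero, which is condition (2).
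\end{proof}

\subsection{Global computation in the projective plane}

\begin{theorem}\label{thm:many}
Let $q\geq2$. The number of pairwise disjoint integral tubes of order $q$ and length $a$ in $X$ is at most $\big(70R(1+1/a)+q\big)^{2}$.
\end{theorem}
\begin{proof}
Let $\ell$ be a prime factor of $q$. Let $d$ be the least multiple of $\ell$ such that
\begin{equation}\label{eq:degree}
d\geq200R(1+1/a).
\end{equation}
Write $m=m(d)$, $g=g(d)$ and $n=\lceil m/5\rceil$. Since $d\geq 200$,
\begin{equation}\label{eq:n}
n\leq\frac{d^{2}}{10}+\frac{3d}{10}+1\leq\frac{d^{2}}{9}\leq\big(70R(1+1/a)+q\big)^{2}.
\end{equation}
So it suffices to show that there are no $n$ disjoint tubes $N_{1},\dots,N_{n}$ of the given kind.

Suppose that they exist. Write $m=m_{1}+\dots+m_{n}$ with $1\leq m_{i}\leq5$. Prescribe $m_{i}$ points in $N_{i}$ whose $z$-coordinates are different and nonzero in $D/\Z_{q}$. Consider the curves $C_{\nu}$ of degree $d$ through these $m$ points, as in Section \ref{sec:degeneration}, and fix a large $\nu$. Let $f$ be the number of wide tubes, and let $e$ be the number of thin tubes which are not good. By Proposition \ref{prop:wide},
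\begin{equation}\label{eq:f}
f\leq dR/a.
\end{equation}

We first bound $e$. A thin tube $N_{i}$ contains at least $m_{i}$ necks. If it is not good, then $0\in\Sigma$ and it contains at least $m_{i}+1$ necks. By Proposition \ref{prop:necks},
$$
m-5f+e\leq g+dR-1.
$$
Since $m\geq g$, this gives
\begin{equation}\label{eq:e}
e\leq dR+5f.
\end{equation}

Now apply Lemma \ref{lem:top} to the solid tori that Lemma \ref{lem:local} provides in the good tubes. Cutting along only some of the necks does not increase the number of pieces. So the number $t$ in Lemma \ref{lem:top} is at most $dR$, and
$$
\sum_{N_{i}\text{ good}}(m_{i}-1)\leq g+dR-\tfrac{2}{9}d^{2}.
$$
The sum of $m_{i}-1$ over all tubes is $m-n$, and each term is at most $4$. So by \eqref{eq:e} the left side is at least
$$
m-n-4(e+f)\geq m-n-4dR-24f.
$$
Using $m-g=3d-1$ we get
$$
\tfrac{2}{9}d^{2}+3d-1\leq n+5dR+24f.
$$
By \eqref{eq:n} we have $n\leq d^{2}/10+3d-1$. Together with \eqref{eq:f} this gives
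$$
\frac{11}{90}\,d^{2}\leq dR\Big(5+\frac{24}{a}\Big).
$$
Hence $d<200R(1+1/a)$, which contradicts \eqref{eq:degree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
Finitely many disjoint Hamiltonian images of the compact set $Y_{I}$ have disjoint neighborhoods. By Lemma \ref{lem:model} these neighborhoods contain integral tubes of order $q$ and of any length $a'<a$. We apply Theorem \ref{thm:many} and let $a'\rightarrow a$. This proves the upper bound.

For the lower bound, $Y_{I}$ lies in a Euclidean cube and $B(R)$ has radius $\sqrt{R/\pi}$. So for large $R$ the ball contains at least $cR^{2}$ disjoint translates of $Y_{I}$, where $c>0$ depends only on $I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:recurrence}]
We use the standard argument, as in \cite{PS}. Choose $R$ such that $B(R)$ contains $Y_{I}$ and the support of $\phi$. Then all the sets $\phi^{k}(Y_{I})$ lie in $B(R)$. Let
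$$
\mathcal{R}=\lbrace k\in\Z\mid\phi^{k}(Y_{I})\cap Y_{I}\neq\emptyset\rbrace.
$$
By Theorem \ref{thm:packing} there is a finite set $Q\subset\Z$ which is maximal among those for which the sets $\phi^{k}(Y_{I})$, $k\in Q$, are pairwise disjoint. Maximality means that $Q+\mathcal{R}=\Z$. Hence $\mathcal{R}$ has lower density at least $1/\abs{Q}$ in the positive integers.
\end{proof}

\begin{remark}\label{rem:q1}
The hypothesis $q\geq2$ enters only through Lemma \ref{lem:local}. In a tube of order $1$, the linking number of the circles $\lbrace\abs{w}=\rho_{\nu}\rbrace\times\lbrace z\rbrace$ with the curve is not determined inside the tube. For one tube we corrected it by adding a second curve. We do not know how to correct it in many tubes at once without raising the degree too much.
\end{remark}

\section{Appendix: a topological lemma}
The following lemma is an inequality of the type of Arnold \cite{Ar} and Tristram \cite{Tr}. It involves no symplectic structure.

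\begin{lemma}\label{lem:top}
Let $C\subset X$ be a smoothly embedded closed connected oriented surface of degree $d>0$ and genus $g$. Let $\ell$ be a prime dividing $d$. Let $V_{i}=S^{1}\times\Delta_{i}$ be finitely many disjoint smoothly embedded compact solid tori in $X$, each transverse to $C$. Assume the following for each $i$.
\begin{enumerate}
\item There are $k_{i}\geq1$ disjoint closed disks $E_{ij}\subset\operatorname{int}\Delta_{i}$ such that $C\cap V_{i}$ is contained in the union of the sets $S^{1}\times\operatorname{int}E_{ij}$ and meets each of them.
\item For $z\in\partial\Delta_{i}$ we have $\lk_{C}(S^{1}\times\lbrace z\rbrace)=0$ in $\Z/\ell$.
\end{enumerate}
Let $t$ be the number of components of $C\setminus\bigcup_{i}V_{i}$. Then
$$
\sum_{i}(k_{i}-1)\leq g+t-\kappa_{\ell}d^{2}.
$$
\end{lemma}
\begin{proof}
Set
$$
U=X\setminus C,\qquad V=\bigcup_{i}V_{i},\qquad F_{i}=\Delta_{i}\setminus\bigcup_{j}\operatorname{int}E_{ij},\qquad W=\bigcup_{i}S^{1}\times F_{i}.
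$$
Then $W\subset V\setminus C\subset U$. Let $\chi$ be the character of Section 2, and let $\mathcal{L}$ be the image of
$$
H_{2}(W;\C_{\chi})\rightarrow H_{2}(U;\C_{\chi}).
$$
The compact hypersurface $W$ is two-sided, so it can be pushed off itself inside $U$. Hence $\mathcal{L}$ is isotropic, and Theorem \ref{thm:rokhlin} gives
\begin{equation}\label{eq:upper}
\dim\mathcal{L}\leq1+g-\kappa_{\ell}d^{2}.
\end{equation}
We bound $\dim\mathcal{L}$ from below in four steps.

\emph{Step 1.} By condition (2) the character $\chi$ is trivial on the circle factor of $S^{1}\times F_{i}$. The K\"unneth formula gives
$$
H_{2}(S^{1}\times F_{i};\C_{\chi})\cong H_{1}(F_{i};\C_{\chi}).
$$
The surface $F_{i}$ has Euler characteristic $1-k_{i}$. Therefore
$$
\dim H_{2}(W;\C_{\chi})\geq\sum_{i}(k_{i}-1).
$$

\emph{Step 2.} The map $H_{2}(W;\C_{\chi})\rightarrow H_{2}(V\setminus C;\C_{\chi})$ is injective. Indeed, put $M_{ij}=(S^{1}\times E_{ij})\setminus C$. By excision,
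$$
H_{3}(V\setminus C,W;\C_{\chi})\cong\bigoplus_{i,j}H_{3}(M_{ij},\partial M_{ij};\C_{\chi}).
$$
By condition (1), each $M_{ij}$ is the complement of a nonempty link in a solid torus. It is connected and noncompact, so its top relative homology vanishes.

\emph{Step 3.} We claim that $\dim H_{3}(U,V\setminus C;\F_{\ell})=t-1$. In this step all coefficients are the constant field $\F_{\ell}$. Since $C$ is connected and $H^{1}(X)=0$, we have
$$
H_{3}(U)\cong H^{1}(X,C)=0.
$$
Thus $H_{3}(U,V\setminus C)$ is the kernel of $H_{2}(V\setminus C)\rightarrow H_{2}(U)$.

The boundary map $H_{3}(V,V\setminus C)\rightarrow H_{2}(V\setminus C)$ is an isomorphism, because $H_{2}(V)=H_{3}(V)=0$. The boundary map $H_{3}(X,U)\rightarrow H_{2}(U)$ is injective, because $H_{3}(X)=0$. By transversality there are compatible Thom isomorphisms
$$
H_{3}(V,V\setminus C)\cong H_{1}(C\cap V),\qquad H_{3}(X,U)\cong H_{1}(C).
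$$
So the kernel in question is isomorphic to the kernel of $H_{1}(C\cap V)\rightarrow H_{1}(C)$. It has dimension $t-1$ by the exact sequence
$$
0\rightarrow H_{2}(C)\rightarrow H_{2}(C,C\cap V)\rightarrow H_{1}(C\cap V)\rightarrow H_{1}(C),
$$
in which the first two groups have dimensions $1$ and $t$.

\emph{Step 4.} Remove a thin open tubular neighborhood of $C$ which is compatible with $V$. This shows that $(U,V\setminus C)$ has the homotopy type of a finite CW pair. Its cellular chain complex twisted by $\chi$ is a finite complex of free modules over $\Z[\zeta]$, where $\zeta=e^{2\pi i/\ell}$. Modulo the ideal $(1-\zeta)$ it becomes the untwisted complex over $\F_{\ell}$. The rank of a matrix cannot increase under this reduction. So by Step 3,
$$
\dim H_{3}(U,V\setminus C;\C_{\chi})\leq t-1.
$$
Hence the kernel of $H_{2}(V\setminus C;\C_{\chi})\rightarrow H_{2}(U;\C_{\chi})$ has dimension at most $t-1$.

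Steps 1, 2 and 4 give
$$
\dim\mathcal{L}\geq\sum_{i}(k_{i}-1)-(t-1).
$$
Comparing this with \eqref{eq:upper} proves the lemma.
\end{proof}

\end{document}
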